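# Instanton moduli spaces and $\mathscr W$-algebras: the non-simply laced and twisted cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple gauge group, and for twisted Uhlenbeck spaces, we identify the equivariant intersection cohomology of the framed Uhlenbeck spaces with a universal Verma module over a possibly twisted $\mathscr W$-algebra. The Poincaré pairing is the Kac–Shapovalov form, and the fundamental classes form a Whittaker vector, with no undetermined signs. This proves a conjecture of Braverman, Finkelberg and Nakajima in all affine types except $A_{2\ell}^{(2)}$.

## 1. Introduction

The aim of this paper is to remove the hypothesis "simply laced" from the theorem of Braverman, Finkelberg and Nakajima [BFN] relating Uhlenbeck spaces to $\mathscr W$-algebras. We introduce the geometric and algebraic objects in §§1.1–1.3 and state the theorem in §1.4. Earlier results are discussed in §1.5, and the earlier methods on which we rely in §1.7.

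### 1.1. Uhlenbeck spaces

Let $G'$ be an almost simple simply connected complex group with dual Coxeter number $h$. Let $\sigma$ be a pinned automorphism of $G'$ of order $e$. We consider two cases:

- **(U)** $e=1$ and $G'$ is arbitrary;
- **(T)** $e\in\{2,3\}$ and $G'$ is of type $A_{2\ell-1}$, $D_{\ell+1}$ or $E_6$.

The group $G=G'^\sigma$ is simply connected. Let $T\subset B$ be its maximal torus and Borel subgroup, $W$ its Weyl group, and $\alpha_i$ ($i\in I$) its simple roots.

Let $\operatorname{Bun}^n_{G'}$ be the moduli space of $G'$-bundles on $\mathbb P^2$ of instanton number $n$, framed along the line at infinity. Let $\mathcal U^n_{G'}$ be its Uhlenbeck space [BFG]. Fix a primitive $e$-th root of unity $\zeta$, and let $\varsigma$ act by $\sigma$ on the group and by $(x,y)\mapsto(x,\zeta y)$ on the plane. Put
$$\operatorname{Bun}^d=(\operatorname{Bun}^{ed}_{G'})^\varsigma,\qquad \mathcal U^d=\text{the closure of }\operatorname{Bun}^d\text{ in }\mathcal U^{ed}_{G'}.$$
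In case (U) this is the usual Uhlenbeck space of $G$. In case (T) it is the twisted Uhlenbeck space of [BFN2]. It is attached to the affine Lie algebra $\mathfrak g'^{(e)}$, and these algebras exhaust the affine types other than $A_{2\ell}^{(2)}$.

### 1.2. Main geometric object

The torus $\mathbb T=T\times\mathbb C^*\times\mathbb C^*$ acts on $\mathcal U^d$. Put $\mathbf A=\mathbb C[\varepsilon_1,\varepsilon_2]$ and $\mathbf A_T=H^*_{\mathbb T}(\mathrm{pt})=\mathbf A\otimes\mathbb C[\mathfrak t]$. Let $\mathbf F,\mathbf F_T$ be their fraction fields, and write $a$ for the variable in $\mathfrak t$. We study
$$M=\bigoplus_d M_d,\quad M_d=\operatorname{IH}^*_{\mathbb T,c}(\mathcal U^d),\qquad M^\vee=\bigoplus_dM_d^\vee,\quad M_d^\vee=\operatorname{IH}^*_{\mathbb T}(\mathcal U^d).$$
Degrees are normalized so that the IC sheaf is self-dual. Both modules are lattices in $M_{\mathbf F}=M\otimes_{\mathbf A_T}\mathbf F_T$. There are three structures.

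1. The group $W$ acts semilinearly.
2. With $\omega$ the Chevalley involution, there is the twisted Poincaré pairing $(m,m')=\int\omega(m)\cdot m'$. It is semilinear in $m$ for $a\mapsto-a$, and $M^\vee$ is the lattice dual to $M$.
3. There are unit classes $|1^d\rangle\in M_d^\vee$ of degree $-2dh$. We write $|a\rangle=|1^0\rangle$.

### 1.3. Main algebraic object: $\mathscr W$-algebras

The Langlands dual of $\mathfrak g'^{(e)}$ is $\mathfrak k^{(r)}$, where $\mathfrak k$ is a simple Lie algebra with a diagram automorphism $\tau$ of order $r$. Let $\mathscr W$ be the $\mathbf A$-form of the $\mathscr W$-algebra of $\mathfrak k$ at shifted level $-\varepsilon_2/\varepsilon_1$ (see §6.1). It has free generators $W^{(\kappa)}$ which are eigenvectors of $\tau$. Their conformal weights $w_\kappa$ are the degrees of the basic invariants of $\mathfrak k$.

| case | $G$ | $\mathfrak k$ | $r$ | $h$ | weights of non-invariant generators |
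|---|---|---|---|---|---|
| (U) | $ADE$ | $\mathfrak g$ | 1 | Coxeter number | none |
| (U) | $B_\ell$ | $A_{2\ell-1}$ | 2 | $2\ell-1$ | $3,5,\dots,2\ell-1$ |
| (U) | $C_\ell$ | $D_{\ell+1}$ | 2 | $\ell+1$ | $\ell+1$ |
| (U) | $F_4$ | $E_6$ | 2 | 9 | $5,9$ |
| (U) | $G_2$ | $D_4$ | 3 | 4 | $4,4$ |
| (T) | $BCFG$ | $\mathfrak g^\vee$ | 1 | Coxeter number | none |

On a $\tau$-twisted module we write $Y(v,z)=\sum_{n\in\mathbb Z}v_nz^{-n/r-\operatorname{wt}v}$, so that $(\tau v)_n=\exp(2\pi\sqrt{-1}\,n/r)\,v_n$. Thus $W^{(\kappa)}_n$ vanishes unless $n$ lies in one residue class modulo $r$. We call such $n$ *admissible* for $\kappa$. Exactly one generator of weight $h$ has $1$ admissible, and we denote it by $W^{\rm top}$.

A *Verma module* is a twisted module with a vector satisfying three conditions: the positive modes kill it, the zero modes act on it by scalars, and the ordered monomials in the admissible negative modes of the generators, applied to it, form a basis.

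### 1.4. The main result

**Theorem 1.4.1.** *In cases (U) and (T), $M$ and $M^\vee$ are $\tau$-twisted $\mathscr W$-modules. The action is $\mathbf A_T$-linear, commutes with $W$, and $v_n$ lowers $d$ by $n$. Moreover:*

1. *$M$ is a Verma module over $\mathbf A_T$ generated by $|a\rangle$. Its highest weight is that of the Fock module (6.1.1); for $r=1$ it is $a/\varepsilon_1-\rho$.*
2. *The twisted Poincaré pairing is the Kac–Shapovalov form.*
3. *After multiplying $W^{\rm top}$ by a nonzero complex number, we have for all $d,n\ge1$*
$$W^{(\kappa)}_n|1^d\rangle=\begin{cases}|1^{d-1}\rangle&\text{if }W^{(\kappa)}=W^{\rm top}\text{ and }n=1,\\0&\text{otherwise.}\end{cases}$$

Taking $W$-invariants gives the same statements for $G\times\mathbb C^*\times\mathbb C^*$-equivariant cohomology. By (2) and (3), for every simple $G$ the Nekrasov partition function $\sum_dQ^d(1^d,1^d)$ of pure gauge theory is the norm of a Whittaker vector.

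**Corollary 1.4.2.** *Consider two instances of case (T) whose groups $G$ have Langlands dual Lie algebras. Their modules $M$ are isomorphic, compatibly with the pairings, under a linear change of equivariant variables with $(\varepsilon_1',\varepsilon_2')=(e\varepsilon_2,\varepsilon_1)$. The isomorphism sends $|1^d\rangle$ to $\gamma^d|1^d\rangle$ for a constant $\gamma\neq0$.*

**Remark 1.4.3.** We do not prove the conjecture in type $A_{2\ell}^{(2)}$. There one of the rank one reductions leads to twisted $SL_3$-bundles, for which we have no analogue of Theorem 4.2.1.

### 1.5. Relation to previous works

The correspondence originates in [AGT]. It was proved in type $A$ by Maulik and Okounkov [MO] and by Schiffmann and Vasserot [SV]. For simply laced $G$ it is [BFN, Theorem 1.4.1], with (3) proved up to a sign depending on $d$. Part (3) removes this sign, as conjectured in [BFN, §8.3]. Their normalization of the action differs from ours only by a rescaling $v_n\mapsto\lambda^nv_n$.

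Keller, Mekareeya, Song and Tachikawa [KMST] predicted that twisted modules govern non-simply laced groups, and checked this at instanton number one. The statement for general affine types is [BFN, Conjecture 1.10.1], and Corollary 1.4.2 is the consequence anticipated there. Borot, Bouchard, Chidambaram and Creutzig [BBCC] study these Whittaker vectors in classical types; their results in types $B$ and $C$ are conditional. As far as we know, the conjecture was open for all non-simply laced and twisted types.

### 1.6. Sketch of the proof

1. Hyperbolic restriction embeds $M$ in a symmetric algebra $N$ on spaces $U^n$. Each simple root gives a Heisenberg algebra acting on $N$, by reduction to $SL_2$.
2. In case (U), a $W$-invariant class of degree four forces the commutation relations between these Heisenberg algebras. Case (T) follows by restricting to $y\neq0$.
3. Hence $N$ is a twisted Fock module. The $\mathscr W$-action commutes with $W$ and so preserves $M$. Comparing two determinants shows that $|a\rangle$ generates $M$.
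4. Degrees and factorization give the Whittaker condition.

### 1.7. Relation to previous works: technical parts

The following ideas come from [BFN]: hyperbolic restriction to rank one, the recovery of $M$ from two opposite chambers, the commutation of $W$ with the Virasoro subalgebras, and the degree argument for the Whittaker condition. We use the correspondence for $SL_2$ as an input. Our proofs of perversity, of the Heisenberg relations, and of generation are different from theirs. They need neither dimension estimates for attracting sets nor a resolution in rank two. The vector fields of §2.2 are the flows of Gibbons and Hermsen [GH].

### 1.8. Organization and conventions

Sections 2 and 3 are preparatory. Section 4 describes the hyperbolic restriction, and Section 5 proves the Heisenberg relations. Parts (1) and (2) of the theorem are proved in Section 6, and part (3) in Section 7.

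Schemes are reduced. For smooth $X$ we put $\mathcal C_X=\mathbb C_X[\dim X]$. A bar denotes reduction modulo $(\varepsilon_1,\varepsilon_2)$. Sign conventions for the equivariant variables are those of [BFN].

## 2. Preliminaries

### 2.1. Stratification and factorization

We use the following results of [BFG], which hold for every $G'$. See also [BFN, §2].

**(F1)** $\operatorname{Bun}^n_{G'}$ is smooth and connected of dimension $2nh$. It is open and dense in the affine variety $\mathcal U^n_{G'}=\bigsqcup_m\operatorname{Bun}^m_{G'}\times S^{n-m}\mathbb A^2$, whose points we write as $(E,D)$. Adding cycles to $D$ defines finite morphisms. The group $G'$, its automorphisms, and the affine transformations of the plane act. Dilations contract $\mathcal U^n_{G'}$ to one point, the *vertex*.

**(F2)** A faithful representation $G'\to SL_N$ embeds $\mathcal U^n_{G'}$ in the ADHM variety of $SL_N$, compatibly with the strata.

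**(F3)** There are maps $\pi_x,\pi_y:\mathcal U^n_{G'}\to S^n\mathbb A^1$ with $\pi_x(E,D)=\pi_x(E)+x(D)$, and likewise for $y$. The support of $\pi_x(E)$ is the set of lines $x=\mathrm{const}$ on which $E$ is nontrivial.

The base change of $\mathcal U^{n_1+n_2}_{G'}$ to pairs of disjoint divisors is the corresponding open subset of $\mathcal U^{n_1}_{G'}\times\mathcal U^{n_2}_{G'}$. We call the resulting étale maps *$x$-charts* and *$y$-charts*. On bundles they are given by gluing. They are associative, commutative and natural, and they commute with adding points.

**(F4)** In case (U), [BFG, Theorem 7.10] computes the stalks of the IC sheaf. The answer is the symmetric algebra on the kernel of a principal nilpotent acting on the nilradical of the maximal parabolic of $\mathfrak k^{(r)}$. In our notation it reads
$$\sum_{d,j}q^dt^j\dim\operatorname{IH}^j_c(\mathcal U^d)=\prod_\kappa\ \prod_{n>0\text{ admissible}}(1-q^nt^{2w_\kappa})^{-1}.\tag{2.1.1}$$

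Theorem 1.4.1(1) will show that (2.1.1) also holds in case (T).

### 2.2. Changing the framing

A framed bundle is the same as a bundle on $\mathbb A^1_x\times\mathbb P^1_y$ which is trivialized along $y=\infty$ and is trivial on almost all lines $x=\mathrm{const}$. Indeed, near $x=\infty$ the trivialization spreads along these lines and provides the extension. So $G'[x]$ acts on $\operatorname{Bun}^n_{G'}$ by changing the trivialization.

**Lemma 2.2.1.** *Let $\xi\in\mathfrak g'$ be nilpotent and $k\ge0$. The action of the group $\{g=\exp(tx^k\xi)\}$ extends to $\mathcal U^n_{G'}$, and $g(E,D)=(gE,D)$.*

*Proof.* By (F2) we may assume $G'=SL_N$. On ADHM data with $[B_1,B_2]+\mathsf I\mathsf J=0$, consider the vector field
$$\dot B_1=0,\quad \dot B_2=-\sum_{p+q=k-1}B_1^p\,\mathsf I\xi\mathsf J\,B_1^q,\quad \dot{\mathsf I}=B_1^k\mathsf I\xi,\quad \dot{\mathsf J}=-\xi\mathsf JB_1^k .$$
It preserves the equation and is invariant under change of basis. Its flow is polynomial because $\xi$ is nilpotent. The flow respects direct sums and fixes summands with $\mathsf I=\mathsf J=0$, so it does not change $D$.

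On $\mathbb A^1\times\mathbb P^1$ the bundle is the cohomology of the monad
$$\mathsf a=(B_1-x,\ y_0B_2-y_1,\ y_0\mathsf J)^t,\qquad \mathsf b=(y_1-y_0B_2,\ B_1-x,\ \mathsf I).$$
Put $Q=\sum_{p+q=k-1}B_1^px^q$ and $R=\sum_{p+q+s=k-2}B_1^p\,\mathsf I\xi\mathsf J\,B_1^qx^s$, and let
$$\psi=\begin{pmatrix}0&0&0\\ y_0R&0&Q\mathsf I\xi\\ y_0\xi\mathsf JQ&0&x^k\xi\end{pmatrix}.$$
Multiplying out gives $\dot{\mathsf a}=-\psi\mathsf a$ and $\dot{\mathsf b}=\mathsf b\psi$. So $\psi$ trivializes the deformation of the bundle, and along $y_0=0$ it acts on the framing by $x^k\xi$. ∎

**Lemma 2.2.2.** *Let $E\in(\operatorname{Bun}^n_{G'})^\varsigma$, and let $y=y_*$ be a line with $\zeta y_*=y_*$. There is a finite product of groups $\{\exp(tx^k\xi)\}$, with $\xi\in\mathfrak g$ nilpotent, whose generic element $g$ makes $gE$ trivial on this line.*

*Proof.* The $\varsigma$-fixed points in the restriction of $E$ to the line form a $G$-bundle $E_0$ on $\mathbb P^1$, which induces that restriction. The element $g$ reglues $E_0$ at $x=\infty$. The Kodaira–Spencer map $\mathfrak g[x]\to H^1(\mathbb P^1,\operatorname{ad}E_0)$ is surjective, because $\mathfrak g((x^{-1}))=\mathfrak g[x]+\mathfrak g[[x^{-1}]]$.

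Nilpotent elements span $\mathfrak g$, so a suitable product gives a versal deformation of $E_0$. Since $G$ is simply connected, its generic member is trivial. ∎

By taking a longer product, one can treat finitely many such lines at once.

### 2.3. Twisted Uhlenbeck spaces

Let $q:\mathbb A^2\to\Sigma=\mathbb A^2/\langle\zeta\rangle$ be the quotient map. Take $\varsigma$-fixed points in a $y$-chart with $e+1$ factors, $e$ of which are permuted cyclically. This gives étale maps
$$\mathcal U^{d_0}\times\mathcal U^{d_1}_{G'}\dashrightarrow\mathcal U^{d_0+d_1}.$$
They are defined where $\pi_y$ of the first factor and the $e$ rotations of $\pi_y$ of the second factor are pairwise disjoint. We call these $y$-charts too.

**Proposition 2.3.1.** *$\operatorname{Bun}^d$ is smooth and connected of dimension $2dh$, and $\mathcal U^d=\bigsqcup_m\operatorname{Bun}^m\times S^{d-m}\Sigma$. The map $\pi=\pi_x/e:\mathcal U^d\to S^d\mathbb A^1$ is well defined and has the factorization property.*

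*Proof.* Assume $e>1$. The fixed locus $(\operatorname{Bun}^n_{G'})^\varsigma$ is smooth. By Lemma 2.2.2, the bundles whose divisor $\pi_y$ avoids $0$ are dense in it. Such a divisor is the sum of the $e$ disjoint rotations of another divisor. Hence $e\mid n$, and these bundles form the image of an open subset of $\operatorname{Bun}^{n/e}_{G'}$ under a $y$-chart. This proves the first assertion.

Applying the divisibility to each factor of an $x$-chart shows that $\pi_x$ is divisible by $e$ on $\operatorname{Bun}^d$, hence on $\mathcal U^d$. So for $(E,D)\in\mathcal U^d$ the invariant cycle $D$ is pulled back from $\Sigma$. Conversely, the $y$-charts show that a dense subset of $\operatorname{Bun}^m\times S^{d-m}\Sigma$ lies in $\mathcal U^d$. Factorization is inherited from (F3). ∎

### 2.4. Fixed points

We attach integers $r_i,e_i$ to each $i\in I$.

- In case (U), put $e_i=1$, and put $r_i=1$ for long $\alpha_i$ and $r_i=r$ for short $\alpha_i$.
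- In case (T), put $r_i=1$, and put $e_i=e$ for long $\alpha_i$ and $e_i=1$ for short $\alpha_i$.

Normalize the invariant form by $(\alpha_i,\alpha_i)=2e_i/r_i$. Let $\Sigma_i$ be the plane with coordinates $(x,y^{e_i})$, and let $q_i:\Sigma_i\to\Sigma$ be the natural map.

For a Levi subgroup $L\supset T$, let $\mathcal U^d_L$ and $\operatorname{Bun}^d_L$ be the fixed loci of its connected center. Then $\mathcal U_T^d=S^d\Sigma$. Let $P_i\supset B$ be the parabolic subgroup attached to $\alpha_i$, and $L_i$ its Levi subgroup.

**Lemma 2.4.1.** *$\operatorname{Bun}^d_{L_i}$ is empty unless $d=r_in$ for an integer $n$, and then it is $\operatorname{Bun}^n_{SL_2}(\Sigma_i)$. This identification extends to a finite morphism*
$$\nu_i:\mathcal U^n_{SL_2}(\Sigma_i)\to\mathcal U^{r_in}_{L_i},\qquad (E,D)\mapsto(E,\,r_iq_i(D)).$$

*Proof.* A fixed framed bundle reduces to the derived group of the centralizer in $G'$. In case (U) this group is $SL_2$, of Dynkin index $r_i$.

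In case (T), $i$ is a $\sigma$-orbit of pairwise orthogonal nodes. If the orbit is free, an invariant $SL_2^e$-bundle is determined by one of its factors. If the orbit is a point, an invariant $SL_2$-bundle descends to $\Sigma$, since $\varsigma$ acts trivially on its fibers over $y=0$ and $y=\infty$.

The variety $\mathcal U^n_{SL_2}$ is normal [CB], its boundary has codimension two, and the target is affine. So the map extends. By continuity the extension is equivariant and compatible with $x$-charts and with both projections.

The $x$-charts reduce the displayed formula, on a dense subset of each stratum, to the case of a $T$-fixed point with $n=1$. The image of such a point is determined by its two projections. Finally, $\nu_i$ commutes with dilations and only the vertex maps to the vertex, so $\nu_i$ is finite. ∎

## 3. Localization

### 3.1. Hyperbolic restriction

Let $P\supset T$ be a parabolic subgroup with Levi subgroup $L$, defined by a cocharacter $\lambda$. Let $j$ be the inclusion of the repelling set of $\lambda$, and $p$ the limit map from this set to $\mathcal U^d_L$. Put
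$$\Phi_P=p_!j^*,\qquad\mathcal F^d_P=\Phi_P\operatorname{IC}(\mathcal U^d),\qquad M_P=\bigoplus_dH^*_{\mathbb T,c}(\mathcal U_L^d,\mathcal F_P^d),\qquad N=M_B .$$
We use the following general properties; see [Br] and [BFN, §§3.3–3.5, 4.5].

- $\Phi_P$ equals the functor $p_*j^!$ formed with the attracting set. So the Verdier dual of $\mathcal F_P^d$ is $\mathcal F^d_{P^-}$.
- $\Phi_P$ preserves purity. So $\mathcal F^d_P$ is, equivariantly, a direct sum of shifted simple perverse sheaves.
- Hyperbolic restriction is transitive. It commutes with charts, exterior products and finite equivariant direct images. It is the identity on complexes supported on the fixed locus.

Since dilations contract everything to the vertex, purity implies that each $M_P$ is free over $\mathbf A_T$. Restriction to repelling sets gives maps $M\to M_{P_i}\to N$, which are isomorphisms over $\mathbf F_T$. We regard all these modules as lattices in $M_{\mathbf F}$. Then $wM_P=M_{wP}$ for $w\in W$.

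### 3.2. Recovering the integral form

Part (2) of the next lemma is the result of [BFN, §3.6].

**Lemma 3.2.1.** (1) *The maps $\bar M\to\bar M_{P_i}\to\bar N$ are injective and are isomorphisms over $\mathbb C(\mathfrak t)$.*

(2) *$M=M_B\cap M_{B^-}$.*

*Proof.* Embed $\mathcal U^d$ equivariantly in a representation of $\mathbb T$ whose weights are all positive on dilations. Let $\lambda$ define $B$. The complement of the repelling set is covered by open sets on which a coordinate of some weight $\mu$ with $\langle\lambda,\mu\rangle>0$ is invertible. So $M_{B,d}/M_d$ is killed by a product of such weights. These weights are nonzero modulo $(\varepsilon_1,\varepsilon_2)$, which gives (1).

Likewise $M_{B^-,d}/M_d$ is killed by a product of weights with $\langle\lambda,\mu\rangle<0$. The two products are coprime, because all weights are positive on dilations. As $M_d$ is free, (2) follows. ∎

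## 4. Hyperbolic restriction on Uhlenbeck spaces

### 4.1. Statement

Let $P$ be $B$ or $P_i$. For a complex $\mathcal A$ on $\mathcal U_L^d$ and a complex $\mathcal B$ on $S^k\Sigma$, let $\mathcal A\star\mathcal B$ be the direct image of $\mathcal A\boxtimes\mathcal B$ under addition of points. Symmetric powers are taken with respect to $\star$. We view $\Sigma$ as the small diagonal in $S^n\Sigma$.

For $n>0$, let $\mathcal P^n_P$ be the sum of the summands of $\mathcal F_P^n$ supported on $\Sigma$. Let $\mathcal I^d_P$ be the IC sheaf of the closure of $\operatorname{Bun}_L^d$. Thus $\mathcal I_B$ is the unit for $\star$, and $\mathcal I_{P_i}=\bigoplus_n\nu_{i*}\operatorname{IC}(\mathcal U^n_{SL_2})$.

The involution $\omega$ preserves the connected variety $\operatorname{Bun}^d_L$ and exchanges its attracting and repelling normal bundles. They therefore have equal rank. So the Thom isomorphism identifies $\mathcal F^d_P$ with $\mathcal I^d_P$ over $\operatorname{Bun}_L^d$, with no shift.

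**Theorem 4.1.1.** *The complex $\mathcal F^d_P$ is perverse, and every simple summand of $\mathcal P^d_P$ is a summand of $q_*\mathcal C_{\mathbb A^2}$. There is a unique isomorphism*
$$\mathcal I_P\star\operatorname{Sym}\Big(\bigoplus_{n>0}\mathcal P^n_P\Big)\cong\bigoplus_d\mathcal F^d_P$$
*which is compatible with $x$-charts, is the Thom isomorphism over $\operatorname{Bun}_L$, and is the inclusion on each $\mathcal P_P^n$.*

### 4.2. The group $SL_2$

The following is the known correspondence for $SL_2$. It is due to [MO] and [SV]; in this form it is contained in [BFN, §§4.8, 4.9, 6.3, 6.4, 6.8, 7.6, 8.1].

**Theorem 4.2.1.** *Let $G'=SL_2$. Theorem 4.1.1 holds for $P=B$, with $\mathcal P_B^n\cong\mathcal C_{\mathbb A^2}$. The multiplicity space of $\mathcal C_{\mathbb A^2}$ is spanned by the fundamental class of the unique top-dimensional component of the attracting set of the point $n\cdot0$.*

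*There are generators $u^n\in H^2_c(\mathcal P^n_B)$, so that $N=\mathbf A_T[u^1,u^2,\dots]$, with the following properties. For $n>0$ put*
$$\mathsf P_{-n}=u^n,\qquad \mathsf P_0=\alpha(a),\qquad \mathsf P_n=-2n\varepsilon_1\varepsilon_2\,\partial/\partial u^n,$$
*and for all $n$ put*
$$\mathsf L_n=-\tfrac14\sum_m:\!\mathsf P_m\mathsf P_{n-m}\!:-\tfrac n2(\varepsilon_1+\varepsilon_2)\mathsf P_n .$$
*Then the $\mathsf L_n$ commute with $W$. The ordered monomials in the $\mathsf L_{-n}$ ($n>0$), applied to $|a\rangle$, form a basis of $M$. Finally, $(\mathsf P_{-n}m,m')=-(m,\mathsf P_nm')$.*

### 4.3. Supports

Let $O\subset\mathcal U^d_L$ be the union of $\operatorname{Bun}^d_L$ and the open set on which $\pi$ is not a multiple of a single point.

**Lemma 4.3.1.** *If the support $K$ of a simple summand of $\mathcal F^d_P$ does not meet $O$, then $K\subset\Sigma$.*

*Proof.* Let $(E,D)\in K$, so that $D\neq0$. Write $D=D_1+D_2$, where $D_2\ne0$ is the part of $D$ on one horizontal line of $\Sigma$.

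If $P=B$, then $E$ is trivial. If $P=P_i$, consider the groups of Lemma 2.2.1 with $\xi\in[\mathfrak l_i,\mathfrak l_i]$. They are connected and commute with $\varsigma$ and with the center of $L_i$, so they preserve $K$. By Lemma 2.2.2 for $SL_2$, we may assume that $E$ is trivial on the lines above the chosen one.

Now $(E,D)$ lies in the image of a $y$-chart in which one factor carries exactly the cycle $D_2$. Translation of this factor in the $x$-direction preserves the domain of the chart and the pull-back of $\mathcal F^d_P$. It therefore preserves the preimage of $K$.

Hence $(E,D_1+D_2')\in K$ for every $x$-translate $D_2'$ of $D_2$. The value of $\pi$ at all these points is a multiple of a single point. So $E$ is trivial, $D_1=0$, and $D_2$ is a multiple of a point. ∎

### 4.4. Preservation of perversity

*Proof of Theorem 4.1.1.* We treat case (U) first and use it for $G'$ in case (T). In each case we argue by induction on $d$, for $B$ and all $P_i$ together.

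Let $\mathcal G_P$ be the part of instanton number $d$ of $\mathcal I_P\star\operatorname{Sym}(\bigoplus_{n<d}\mathcal P^n_P)$. It is a semisimple perverse sheaf, and the support of each of its simple summands meets $O$. The set $O$ is covered by $\operatorname{Bun}^d_L$ and the images of the $x$-charts.

On the charts, the induction hypothesis identifies $\mathcal G_P$ with $\mathcal F^d_P$. On $\operatorname{Bun}^d_L$, the Thom isomorphism does so. These identifications agree on overlaps, because the charts are associative and the Thom isomorphism is multiplicative. They glue over $O$, and Lemma 4.3.1 gives
$$\mathcal F_P^d\cong\mathcal G_P\oplus\mathcal P^d_P .$$

Call a shifted simple summand of $\mathcal P^d_B$ *bad* if it is not a summand of $q_*\mathcal C_{\mathbb A^2}$.

- In case (U), translation invariance shows that a bad summand is $\mathcal C_{\mathbb A^2}[s]$ with $s\ne0$.
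- In case (T), a $y$-chart and case (U) for $G'$ show that a bad summand is supported on the line $y=0$. It is then $\mathcal C_{\mathbb A^1}[s]$ for some $s$.

The dual of $\mathcal F^d_B$ is $\mathcal F^d_{B^-}$, which is isomorphic to $\mathcal F^d_B$ by conjugation. So if there is a bad summand, there is one with $s>0$ in case (U), or with $s\geq0$ in case (T). Then $N_d$ is nonzero in some degree $\le1$. We show that this is impossible.

By transitivity, $\mathcal F_B^d=\Phi(\mathcal G_{P_i})\oplus\mathcal P^d_{P_i}$, where $\Phi$ is hyperbolic restriction from $L_i$ to $T$. By Lemma 2.4.1 and Theorem 4.2.1, $\Phi(\mathcal G_{P_i})$ is a summand of a sum of nonempty $\star$-products of copies of $q_*\mathcal C_{\mathbb A^2}$. Its compactly supported cohomology lies in degrees $\ge2$. Therefore
$$N_d^{\le1}\subset M_{P_i}\subset M_{s_iB}.$$
Conjugating by $w$ gives $M^{\le1}_{wB,d}\subset M_{ws_iB}$ for all $w$ and $i$. Hence $N_d^{\le1}\subset M_{B^-}$, and Lemma 3.2.1 gives $N_d^{\le1}\subset M$.

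But translation in $x$ makes $\mathcal U^d$ the product of $\mathbb A^1$ and a cone of positive dimension. The costalk of the IC sheaf at the vertex of this cone lies in degrees $\geq1$. So $M_d^{\le1}=0$.

Thus $\mathcal P^d_B$ has no bad summands, and neither has its summand $\mathcal P^d_{P_i}$. In particular $\mathcal F^d_P$ is perverse and semisimple. The isomorphism over $O$ then extends uniquely to $\mathcal G_P$, which completes the induction. ∎

### 4.5. The spaces $U^n$

For $n>0$ put $U^n=H^2_c(\Sigma,\mathcal P^n_B)$ and $U^n_i=H^2_c(\Sigma,\mathcal P^n_{P_i})$. The other compactly supported cohomology groups of these sheaves vanish.

Apply $\Phi$ to the isomorphism of Theorem 4.1.1 for $P_i$, and use Theorem 4.2.1. By uniqueness, the result is the isomorphism for $B$. So $\mathcal P_B^n=q_{i*}\mathcal C_{\Sigma_i}\oplus\mathcal P^n_{P_i}$ if $r_i\mid n$, and $\mathcal P^n_B=\mathcal P^n_{P_i}$ otherwise. Taking cohomology gives compatible decompositions
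$$N=\mathbf A_T\otimes\operatorname{Sym}\Big(\bigoplus_{n>0}U^n\Big),\qquad M_{P_i}=M_{SL_2}\otimes\operatorname{Sym}\Big(\bigoplus_{n>0}U_i^n\Big).\tag{4.5.1}$$
Here $M_{SL_2}$ has its scalars extended to $\mathbf A_T$ by $\alpha\mapsto\alpha_i$ and $\varepsilon_2\mapsto e_i\varepsilon_2$.

For $r_i\mid n$, let $u_i^n\in U^n$ be the image of $u^{n/r_i}$, so that $U^n=\mathbb Cu_i^n\oplus U_i^n$. Let $f_i^n$ be the functional with kernel $U_i^n$ and $f_i^n(u_i^n)=2$. For other $n$ put $u_i^n=0$ and $f_i^n=0$. Put also $U^0=\mathfrak t^*$, $u_i^0=\alpha_i$, $f_i^0=\alpha_i^\vee$ and $U_i^0=\ker\alpha_i^\vee$. Then $\bar N=\operatorname{Sym}(\bigoplus_{n\ge0}U^n)$.

The operators of Theorem 4.2.1 become
$$\mathsf P^i_{-n}=u^n_i\ \ (n\ge0),\qquad \mathsf P^i_n=-\tfrac{ne_i}{r_i}\varepsilon_1\varepsilon_2\,\partial_{f_i^n}\ \ (n>0),$$
$$\mathsf L^i_n=-\tfrac14\sum_m:\!\mathsf P^i_m\mathsf P^i_{n-m}\!:-\tfrac n{2r_i}\epsilon_i\mathsf P^i_n,\qquad\text{where }\epsilon_i=\varepsilon_1+e_i\varepsilon_2 .$$

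**Lemma 4.5.2.** (1) *The reflection $s_i$ commutes with the $\mathsf L^i_n$ and acts trivially on the second factor of $M_{P_i}$ in (4.5.1).*

(2) *$\bar M_{P_i}$ is the subring of $\bar N$ generated by $\alpha_i$, the spaces $U_i^n$ ($n\geq0$), and the elements $\ell_i^n=\sum_{m=0}^nu_i^mu_i^{n-m}$ ($n>0$). The reflection $s_i$ acts on $\bar N$ as the algebra automorphism given on $U^n$ by $v\mapsto v-f_i^n(v)u_i^n$.*

(3) *There are $\eta_i\in\mathbb C^*$ with $(\mathsf P^i_{-n}m,m')=-\eta_i^n(m,\mathsf P^i_nm')$.*

*Proof.* (1) The decomposition of $\mathcal F_{P_i}$ is a decomposition of perverse sheaves, so it is equivariant for the connected group $L_i$. This group acts trivially on $\Sigma$. Now use Theorem 4.2.1.

(2) Modulo $(\varepsilon_1,\varepsilon_2)$ the operator $\mathsf L^i_{-n}$ is multiplication by $-\ell^n_i/4$. This gives the first assertion. By (1), $s_i$ agrees with the stated automorphism on $\bar M_{P_i}$. It therefore agrees with it on $\bar N\otimes\mathbb C(\mathfrak t)$.

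(3) The pairing on $M_{P_i}$ is induced by $\omega$ and the duality between $\mathcal F_{P_i}$ and $\mathcal F_{P_i^-}$ [BFN, §6.8]. This duality is compatible with charts. A morphism of semisimple perverse sheaves is determined at the generic points of their supports. So the pairing is a tensor product with respect to (4.5.1).

On the simple sheaf $\mathcal I^n_{P_i}$ the duality is a multiple of the standard one. By factorization the multiple has the form $\eta_i^n$. Theorem 4.2.1 now applies. ∎

## 5. Heisenberg algebra

### 5.1. Commutation relations

By a *rescaling* we mean a substitution $u_i^n\mapsto c_i^nu_i^n$, $f_i^n\mapsto c_i^{-n}f_i^n$ with $c_i\in\mathbb C^*$. It preserves Lemma 4.5.2, with $\eta_i$ replaced by $c_i^2\eta_i$. Put $C^n_{ij}=f_i^n(u_j^n)$, so that $C^0$ is the Cartan matrix.

**Proposition 5.1.1.** *The vectors $u_i^n$ with $r_i\mid n$ form a basis of $U^n$. After a rescaling, $C^n_{ij}=C^0_{ij}$ whenever $r_i$ and $r_j$ divide $n$. Consequently*
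$$[\mathsf P^i_m,\mathsf P^j_n]=-m\,\delta_{m+n,0}\,(\alpha_i,\alpha_j)\,\varepsilon_1\varepsilon_2\qquad(r_i\mid m,\ r_j\mid n).$$
*One may also arrange that $(\mathsf P^i_{-n}m,m')=-(m,\mathsf P^i_nm')$ for all $i$ and $n$.*

We prove the first two assertions in §§5.2 and 5.3. The last assertion follows from them. Indeed, exchanging the arguments of the pairing amounts to $a\mapsto-a$. On the other hand, $(u_i^n,u_j^n)=\eta_i^nn(\alpha_i,\alpha_j)\varepsilon_1\varepsilon_2$ when $r_i$ and $r_j$ divide $n$. So $\eta_i^n=\eta_j^n$ for adjacent $i,j$ and such $n$.

The nodes with $r_i=1$ form a nonempty connected subdiagram. Hence there is a single $\eta$ with $\eta_i^n=\eta^n$ whenever $r_i\mid n$. A rescaling with all $c_i$ equal makes $\eta=1$ and does not change $C^n$.

### 5.2. The untwisted case

By (2.1.1), $M_d$ vanishes in degrees less than $4$ when $d>0$, and $M^4_d\neq0$ when $r\mid d$. Comparing the ranks of $M$ and $N$ gives $\dim U^n=\#\{i:r_i\mid n\}$.

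A vector in $\bigcap_iU^n_i$ with $n>0$ is fixed by $W$ in $M_{\mathbf F}$, by Lemma 4.5.2(1). It therefore lies in $M_B\cap M_{B^-}=M$. Having degree $2$, it is zero. Thus the $f_i^n$ span the dual of $U^n$, and the representation of $W$ on $U^n$ has no invariants. Since $W$ acts trivially on $U^n$ modulo the span of the $u_i^n$, these vectors span $U^n$. By the dimension count, the nonzero ones form a basis.

Let $r\mid d$ and $d>0$, and choose $0\neq\Omega\in M_d^4$. This is the lowest degree, so $M_d^4=\operatorname{IH}^4_c(\mathcal U^d)$. The connected group $G$ acts trivially on this space, so $\Omega$ is $W$-invariant.

Its image $\bar\Omega\in\bar N$ is a nonzero $W$-invariant quadratic polynomial which lies in every $\bar M_{P_i}$. By Lemma 4.5.2(2),
$$\bar\Omega\in x_i(d)\,\ell_i^d+\operatorname{Sym}^2\Big(\bigoplus_{n\ge0}U_i^n\Big)$$
for some scalars $x_i(d)$. Thus $\partial_{f_i^m}\bar\Omega=4x_i(d)\,u_i^{d-m}$ for $0\le m\le d$. Equality of mixed partial derivatives gives
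$$x_i(m+n)\,C^n_{ji}=x_j(m+n)\,C^m_{ij}\qquad(r\mid m+n>0).\tag{5.2.1}$$

The $x_i(d)$ are not all zero, since the $f_i^m$ span and $\bar\Omega\neq0$. Take $m=0$ in (5.2.1). If $x_i(d)=0$, then $x_j(d)=0$ for every neighbour $j$ of $i$. So no $x_i(d)$ vanishes. The same equation shows that $C^d_{ji}=0$ when $i\neq j$ are not adjacent.

For adjacent $i,j$ put $t(d)=C^d_{ji}/C^0_{ji}$. The case $m=0$, used for both orders of $i$ and $j$, gives
$$\frac{x_j(d)}{x_i(d)}=t(d)\,\frac{C^0_{ji}}{C^0_{ij}},\qquad C^d_{ij}=\frac{C^0_{ij}}{t(d)}.$$
Substituting in (5.2.1) yields $t(m+n)=t(m)t(n)$ for multiples $m,n$ of $r$. The Dynkin diagram is a tree, so one rescaling makes $t=1$ on every edge. This settles the case $r\mid n$, and it gives $x_i(d)=x_j(d)$ for all long roots $\alpha_i,\alpha_j$.

It remains to treat distinct long roots $\alpha_i,\alpha_j$ when $r\nmid n$. Then $r=2$, since $G_2$ has only one long simple root. Equation (5.2.1) gives $C^n_{ji}=C^m_{ij}$ for all odd $m$ and $n$. So $C^n_{ij}=C^n_{ji}=\gamma_{ij}$ is independent of the odd number $n$.

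On the plane spanned by $u_i^n$ and $u_j^n$, the product $s_is_j$ is nontrivial and has trace $\gamma_{ij}^2-2$. The Coxeter relations give $\gamma_{ij}=0$ if $i,j$ are not adjacent, and $\gamma_{ij}=\pm1$ if they are. A rescaling with $c_i=\pm1$ makes $\gamma_{ij}=-1$ on every edge and does not affect even $n$. ∎

### 5.3. The twisted case

Apply §5.2 to $G'$. We obtain spaces $U'^n$ with vectors $u_p^n$ and functionals $f_p^n$, indexed by the nodes $p$ of $G'$. We take them before any rescaling. There are constants $c_p$ such that $c_p^nu_p^n\mapsto\alpha'_p$ identifies $U'^n$ with $\mathfrak t'^*$ and identifies $c_p^{-n}f_p^n$ with the coroot $\alpha_p'^\vee$.

By naturality $\sigma$ permutes the $u_p^n$ and the $f_p^n$. Invariance of the numbers $f^1_p(u^1_{p'})$ shows that $c_{\sigma p}/c_p$ takes the same value at adjacent nodes. Since $\sigma$ fixes a node, $c_{\sigma p}=c_p$ for all $p$. So the identification $U'^n=\mathfrak t'^*$ commutes with $\sigma$.

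By the $y$-chart, the pull-back of $\mathcal P^n_B$ to $\{y\ne0\}\subset\mathbb A^2$ is constant with fiber $U'^n$. The deck transformations act through $\sigma$. By Theorem 4.1.1, $\mathcal P^n_B$ is the intermediate extension of its restriction to $y\neq0$. Hence $U^n$ is the space of $\sigma$-coinvariants of $U'^n$, which is $\mathfrak t^*$. The projection $U'^n\to U^n$ is the natural map from the costalk at a point with $y\neq0$.

The chart is $T$-equivariant and étale. It matches $L_i$-bundles with bundles for the product of the groups $SL_2$ indexed by $p\in i$. It also matches the Thom isomorphisms and the fundamental classes of attracting sets.

By Theorem 4.2.1, $u^n$ is such a fundamental class tensored with the class of a point, times a constant depending only on $n$. It follows that $u_i^n$ is the image of $u_p^n$ for any $p\in i$. That is, $u_i^n=c_p^{-n}\alpha_i$.

By transitivity, the pull-back of $\mathcal P^n_{P_i}$ is contained in $\mathcal P^n_{P_p}$ for each $p\in i$. So the hyperplane $U_i^n$ is killed by $\alpha_i^\vee=\sum_{p\in i}\alpha_p'^\vee$. Rescaling by $c_i=c_p$ gives $u_i^n=\alpha_i$ and $f_i^n=\alpha_i^\vee$. ∎

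## 6. $\mathscr W$-algebra representation

### 6.1. The Fock module

The $\tau$-orbits on the Dynkin diagram of $\mathfrak k$ are indexed by $I$. The orbit $i$ consists of $r/r_i$ pairwise orthogonal nodes. Normalize the simple coroots $\beta_p$ of $\mathfrak k$ by $(\beta_p,\beta_p)=2e_i$ for $p\in i$.

Let $\mathfrak{Heis}$ be the Heisenberg vertex algebra over $\mathbf A$ with generators $b_p$ satisfying
$$b_p(z)b_{p'}(w)\sim-\varepsilon_1\varepsilon_2(\beta_p,\beta_{p'})/(z-w)^2 .$$
Let $\mathfrak{Vir}_p$ be the subalgebra generated by $T_p=-\frac14:\!b_p^2\!:+\frac12\epsilon_i\partial b_p$. We use two facts, due to Feigin and Frenkel (see [FB, Ch. 15]) and, over $\mathbf A$, to [BFN, §§B.2, B.5, B.6].

**(W1)** $\mathscr W$ consists of the elements of $\mathfrak{Heis}$ which, over $\mathbf F$, lie in $\mathfrak{Vir}_p\otimes\mathfrak{Heis}(\beta_p^\perp)$ for every $p$.

**(W2)** Give $b_p,\varepsilon_1,\varepsilon_2$ degree $2$ and $\partial$ degree $0$. Then $\mathscr W$ is freely generated by elements $W^{(\kappa)}$ of degree $2w_\kappa$. Modulo $(\varepsilon_1,\varepsilon_2)$ they are basic invariant polynomials $F^{(\kappa)}(b)$.

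Choosing the $F^{(\kappa)}$ to be eigenvectors of $\tau$ and projecting, we may take the $W^{(\kappa)}$ to be eigenvectors too.

Choose a representative $p$ in each orbit $i$, so that adjacent orbits have adjacent representatives. Define operators on $N$ by
$$(b_p)_n=\frac{r_i}{r}\mathsf P^i_n-\epsilon_i\delta_{n,0},\qquad(b_{\tau^sp})_n=\exp(2\pi\sqrt{-1}\,sn/r)\,(b_p)_n .\tag{6.1.1}$$

Take representatives $p\in i$, $p'\in j$ and an integer $n$ divisible by $r_i$ and $r_j$. The projections of $\beta_p$ and $\beta_{p'}$ to the $n$-th and $(-n)$-th eigenspaces of $\tau$ have product $(r_ir_j/r)(\alpha_i,\alpha_j)$. So Proposition 5.1.1 says that (6.1.1) satisfies the twisted Heisenberg relations, and that $N$ is the Fock module.

Hence $N$ is a $\tau$-twisted $\mathfrak{Heis}$-module (see [BK]). Twisted vertex operators are normally ordered products corrected by contractions, and each contraction is divisible by $\varepsilon_1\varepsilon_2$. So the action is defined over $\mathbf A$. Substituting (6.1.1) in $T_p$ gives
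$$(T_p)_n=(r_i/r)^2\,\mathsf L^i_n+\delta_{n,0}\cdot(\text{an element of }\mathbf A).\tag{6.1.2}$$

### 6.2. Action on the integral form

**Proposition 6.2.1.** *The action of $\mathscr W$ on $M_{\mathbf F}$ commutes with $W$ and preserves $M$.*

*Proof.* Fix $i$. The nodes in $i$ are orthogonal. So by (W1), $\mathscr W$ lies, over $\mathbf F$, in the subalgebra generated by the $T_p$ ($p\in i$) and the Heisenberg fields orthogonal to all $\beta_p$ with $p\in i$.

The modes of the $T_p$ commute with $s_i$, by (6.1.2) and Lemma 4.5.2(1). The nonzero modes of the orthogonal fields act on the second factor in (4.5.1), and their zero modes are $s_i$-invariant scalars. So they also commute with $s_i$. The same then holds for the subalgebra that these fields generate.

Thus $\mathscr W$ commutes with $W$. It preserves $M_B$, hence also $M_{B^-}=w_0M_B$. By Lemma 3.2.1 it preserves $M$. ∎

### 6.3. The universal Verma module

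*Proof of Theorem 1.4.1(1).* The positive modes kill $|a\rangle$, and the zero modes act on it as in the Fock module. By the graded Nakayama lemma, it suffices to show that the ordered monomials give a basis of each $\bar M_d$.

Let $\phi(z)=\sum_{n\geq0}\phi_nz^{n/r}$ be the reduction of the collection of fields $z\,b_p(z)$. On $\bar N$ the annihilation operators and the contractions vanish. So $W^{(\kappa)}_{-n}$ acts by multiplication by the coefficient of $z^{n/r}$ in $F^{(\kappa)}(\phi(z))$. This coefficient is $dF^{(\kappa)}_{\phi_0}(\phi_n)$ plus terms of higher order in the $\phi_m$ with $m>0$.

Here $\phi_n$ is the generic element of an eigenspace of $\tau$, with coordinates the basis $u_i^n$ of $U^n$. The element $\phi_0$ is the generic $\tau$-invariant one, so it is regular and $dF_{\phi_0}$ is invertible.

It follows that the linear terms, for those $\kappa$ with $-n$ admissible, form a square matrix. Its determinant $\mathrm{Jac}_n\in\mathbb C[\mathfrak t]$ is nonzero of polynomial degree $\sum(w_\kappa-1)$, the sum being over the same $\kappa$.

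Put $r_\alpha=r_i$ when the root $\alpha$ is conjugate to $\alpha_i$. Then
$$\deg\mathrm{Jac}_n=\#\{\alpha>0:r_\alpha\mid n\}.\tag{6.3.1}$$
For $r\mid n$ this holds because the invariant generators have the degrees of $W$. Otherwise the table in §1.3 gives $\ell(\ell-1)$, $\ell$, $12$ and $3$ in types $B_\ell$, $C_\ell$, $F_4$ and $G_2$. These are the numbers of positive long roots.

Put $m_n=\sum_{s\ge1}\operatorname{rank}N_{d-sn}$. This is the total exponent of a given variable from $U^n$ over all monomials of $\bar N_d$. Filtering by the number of variables shows that the ordered monomials have determinant $\prod_n\mathrm{Jac}_n^{m_n}$ with respect to the monomial basis of $\bar N_d$.

Let $\delta$ be the determinant of $\bar M_d\to\bar N_d$. The ordered monomials lie in $\bar M_d$, so $\delta$ divides $\prod_n\mathrm{Jac}_n^{m_n}$.

On the other hand, $\ell_i^n=2\alpha_iu_i^n+\cdots$. The same filtration shows that $\bar M_{P_i,d}\to\bar N_d$ has determinant $\prod_{r_i\mid n}\alpha_i^{m_n}$, up to a constant. This determinant divides $\delta$. Since $W$ acts on both $\bar M_d$ and $\bar N_d$, the polynomial $\delta$ is $W$-invariant up to scalars. Hence it is divisible by
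$$\prod_{\alpha>0}\ \prod_{r_\alpha\mid n}\alpha^{m_n}.$$

By (6.3.1) this product has the same degree as $\prod_n\mathrm{Jac}_n^{m_n}$. So $\delta$ equals the latter up to a constant, and the ordered monomials form a basis of $\bar M_d$. ∎

### 6.4. Kac–Shapovalov form

Let $\Lambda$ be the Virasoro operator $L_1$ of the conformal vector of $\mathscr W\otimes\mathbf F$, acting on $\mathfrak{Heis}\otimes\mathbf F$. For $p\in i$ we have $[\Lambda,b_{p,n}]=-nb_{p,n+1}+2\epsilon_i\delta_{n,-1}$. So $\Lambda$ preserves $\mathfrak{Heis}$, hence also $\mathscr W$, and $\Lambda W^{(\kappa)}\equiv0$ modulo $(\varepsilon_1,\varepsilon_2)$.

Let $\iota$ be the diagram automorphism $\tau^sp\mapsto\tau^{-s}p$, where $p$ runs over the chosen representatives. It is trivial unless $r=3$. Put
$$\theta(v_n)=(-1)^{\operatorname{wt}v}\,(\exp(\Lambda)\,\iota v)_{-n}.$$
This is the usual formula for the contragredient module, composed with $\iota$ so that the result is again $\tau$-twisted.

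The *Kac–Shapovalov form* is the form, semilinear in its first argument for $a\mapsto-a$, such that
$$(v_nm,m')=(m,\theta(v_n)m')\quad(v\in\mathscr W),\qquad(|a\rangle,|a\rangle)=1 .$$
It is unique because $|a\rangle$ generates $M$.

*Proof of Theorem 1.4.1(2).* For $v=b_p$ we have $\theta((b_p)_n)=-(b_{\iota p})_{-n}-2\epsilon_i\delta_{n,0}$. By (6.1.1), the identity above for these $v$ is the last assertion of Proposition 5.1.1.

The $b_p$ generate $\mathfrak{Heis}$. So the Poincaré pairing defines a morphism of twisted $\mathfrak{Heis}$-modules from $N$ to its contragredient, and the identity holds for all $v$. ∎

Since $\theta$ preserves the modes of $\mathscr W$, the dual lattice $M^\vee$ is also stable under $\mathscr W$.

## 7. Whittaker state

### 7.1. Multiplicativity of the integral

**Lemma 7.1.1.** *Let $\xi\in\bar M_1$. Its power $\xi^d\in\bar N$ lies in $\bar M_d$, and $\int\xi^d=(\int\xi)^d$.*

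*Proof.* By freeness, $\bar M_d=\operatorname{IH}^*_{T,c}(\mathcal U^d)$. Choose disjoint discs $D_1,\dots,D_d$ in the $x$-line. By translation invariance, $\xi$ is the extension by zero of a class $\xi_k$ with compact support in $\pi^{-1}(D_k)\subset\mathcal U^1$.

The $x$-chart identifies $\prod_k\pi^{-1}(D_k)$ with a $T$-invariant open subset of $\mathcal U^d$. Extend $\xi_1\boxtimes\dots\boxtimes\xi_d$ by zero. The resulting class in $\bar M_d$ has integral $(\int\xi)^d$.

Restriction to the repelling set commutes with exterior products and with extension by zero. The isomorphism of Theorem 4.1.1 is compatible with the chart. So the image of this class in $\bar N$ is $\xi^d$. ∎

### 7.2. Whittaker condition

*Proof of Theorem 1.4.1(3).* The class $W^{(\kappa)}_n|1^d\rangle\in M^\vee_{d-n}$ has degree $2w_\kappa-2dh$. Since $\mathcal U^{d-n}$ is irreducible, the lowest degree of $M^\vee_{d-n}$ is $-2(d-n)h$, and $|1^{d-n}\rangle$ spans this degree. So the class vanishes unless $w_\kappa\ge nh$.

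In every row of the table, the Coxeter number of $\mathfrak k$ is less than $2h$. Moreover, the generators for which $1$ is admissible have weight at most $h$, with equality only for $W^{\rm top}$. Hence only $W^{\rm top}_1$ can act nontrivially, and
$$W^{\rm top}_1|1^d\rangle=\gamma_d|1^{d-1}\rangle\qquad\text{with }\gamma_d\in\mathbb C .$$

Modulo $(\varepsilon_1,\varepsilon_2)$, the operator $\theta(W_1^{\rm top})$ equals $\pm(\iota W^{\rm top})_{-1}$. It is therefore multiplication by an element $\xi\in\bar M_1$. Since $(1^d,m)=\int m$, part (2) and Lemma 7.1.1 give
$$\gamma_1\cdots\gamma_d=\int\xi^d=\Big(\int\xi\Big)^d=\gamma_1^d .$$

Apply part (1) to the generators $\iota W^{(\kappa)}$. It shows that $\bar M_1$ has a basis consisting of $\xi$ and elements of degree less than $2h$. The integral kills the latter, but it is not identically zero on $\bar M_1$. So $\gamma_1\ne0$, and hence $\gamma_d=\gamma_1$ for all $d$. Dividing $W^{\rm top}$ by $\gamma_1$ finishes the proof. ∎

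### 7.3. Feigin–Frenkel duality

*Proof of Corollary 1.4.2.* Mark the second instance with primes, so that $e_i'=e/e_i$ and its Cartan matrix is the transpose of the first. Put
$$(\varepsilon_1',\varepsilon_2')=(e\varepsilon_2,\varepsilon_1),\qquad \mathsf P'^i_n=(e/e_i)\,\mathsf P^i_n .$$
The case $n=0$ defines the change of the variable $a$.

These operators satisfy the primed relations of Proposition 5.1.1. Also $\epsilon_i'=(e/e_i)\epsilon_i$, so $\mathsf L'^i_n=(e/e_i)^2\mathsf L^i_n$. We obtain an isomorphism $N'\cong N$ which preserves the pairings and is an algebra isomorphism.

By Lemma 4.5.2(1), this isomorphism commutes with every $s_i$. By Lemma 3.2.1 it identifies $M'$ with $M$, and hence also their dual lattices. It sends $|1^d\rangle$ to a nonzero multiple of $|1^d\rangle$, since these classes span the lowest degrees. By Lemma 7.1.1, the multiple is the $d$-th power of the multiple for $d=1$. ∎

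## References

[AGT] L. F. Alday, D. Gaiotto, Y. Tachikawa, *Liouville correlation functions from four-dimensional gauge theories*, Lett. Math. Phys. 91 (2010), 167–197.

[BBCC] G. Borot, V. Bouchard, N. K. Chidambaram, T. Creutzig, *Whittaker vectors for $\mathcal W$-algebras from topological recursion*, arXiv:2104.04516.

[BFG] A. Braverman, M. Finkelberg, D. Gaitsgory, *Uhlenbeck spaces via affine Lie algebras*, Progr. Math. 244 (2006), 17–135; arXiv:math/0301176.

[BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Instanton moduli spaces and $\mathscr W$-algebras*, Astérisque 385 (2016); arXiv:1406.2381.

[BFN2] A. Braverman, M. Finkelberg, H. Nakajima, *Kazhdan–Lusztig conjecture via zastava spaces*, arXiv:2007.09799.

[BK] B. Bakalov, V. Kac, *Twisted modules over lattice vertex algebras*, arXiv:math/0402315.

[Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003), 209–216.

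[CB] W. Crawley-Boevey, *Normality of Marsden–Weinstein reductions for representations of quivers*, Math. Ann. 325 (2003), 55–79.

[FB] E. Frenkel, D. Ben-Zvi, *Vertex algebras and algebraic curves*, 2nd ed., Amer. Math. Soc., 2004.

[GH] J. Gibbons, T. Hermsen, *A generalisation of the Calogero–Moser system*, Physica D 11 (1984), 337–348.

[KMST] C. A. Keller, N. Mekareeya, J. Song, Y. Tachikawa, *The ABCDEFG of instantons and W-algebras*, JHEP 03 (2012), 045; arXiv:1111.5624.

[MO] D. Maulik, A. Okounkov, *Quantum groups and quantum cohomology*, Astérisque 408 (2019).

[SV] O. Schiffmann, E. Vasserot, *Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$*, Publ. Math. IHÉS 118 (2013), 213–342.
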